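\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\wt}{\omega}
\newcommand{\Oh}{\hat O}
\newcommand{\lft}{\mathrm{left}}
\newcommand{\rgt}{\mathrm{right}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\hd}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Farthest-site Voronoi diagrams on planar graphs,\\ and the exact diameter in $n^{1+o(1)}$ time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a data structure for farthest-site queries in directed planar graphs with real arc lengths. An $n$-vertex graph is preprocessed once, in $n^{1+o(1)}$ time. After that, any set $S$ of additively weighted sites, placed anywhere in the graph, can be processed in $|S|\,n^{o(1)}$ time so that the farthest site from a query vertex is found in $n^{o(1)}$ time.

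It follows that the diameter, the radius and all vertex eccentricities of a planar graph can be computed exactly and deterministically in $n^{1+o(1)}$ time, which is optimal up to the $n^{o(1)}$ factor. This improves the $\tilde O(n^{5/3})$ bound of Gawrychowski, Kaplan, Mozes, Sharir and Weimann and the recent $\tilde O(n^{3/2})$ bound of Zheng and Prigan, and answers a question of Abboud, Mozes and Weimann.
\end{abstract}

\section{Introduction}

The \emph{eccentricity} of a vertex in a weighted directed graph is the greatest distance from it to any vertex. The largest eccentricity is the \emph{diameter}, and the smallest is the \emph{radius}. A basic question is how much faster these numbers can be found than the whole distance matrix. For general sparse graphs little can be gained, since an $O(n^{2-\varepsilon})$-time algorithm for the diameter would refute the strong exponential time hypothesis~\cite{RV13}.

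For planar graphs, Cabello~\cite{Cabello} obtained the first truly subquadratic algorithm, with expected running time $\tilde O(n^{11/6})$.\footnote{We write $\tilde O$ to suppress factors polylogarithmic in $n$, and $\Oh$ to suppress factors $n^{o(1)}$.} Gawrychowski, Kaplan, Mozes, Sharir and Weimann~\cite{GKMSW} gave a deterministic $\tilde O(n^{5/3})$-time algorithm. Their bound stood until 2026, when Fredslund-Hansen, Mozes and Weimann~\cite{FMW} obtained $\tilde O(n^{8/5})$ for unweighted undirected planar graphs, and Zheng and Prigan~\cite{ZP} obtained $\tilde O(n^{3/2})$ for weighted directed ones. Near-linear time has been reached only for $(1+\varepsilon)$-approximations, first in undirected graphs~\cite{WY} and very recently in directed graphs~\cite{AKMR}. Abboud, Mozes and Weimann~\cite{AMW} asked whether the exact problem can be solved in $n^{1+o(1)}$ time.

\hd{Voronoi diagrams on planar graphs.}
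Let $S$ be a set of vertices, called \emph{sites}, with real weights $\wt(\cdot)$, and put $f_a(v)=\wt(a)+d(a,v)$ for $a\in S$. The usual additively weighted Voronoi diagram assigns each vertex $v$ to the site that minimizes $f_a(v)$. The \emph{farthest-site} diagram assigns it to the site that maximizes $f_a(v)$.

\hd{The previous approach.}
The algorithms of~\cite{Cabello,GKMSW,ZP} use nearest-site diagrams. They divide the graph into pieces. For each source and each relevant piece they build the diagram whose sites are the boundary vertices of the piece, weighted by their distances from the source, and then they find the farthest vertex in every cell. For example, Theorem~1.1 of~\cite{GKMSW} does this in $\tilde O(b)$ time per diagram, after $\tilde O(rb^2)$ preprocessing, for a piece with $r$ vertices and $b$ sites on $O(1)$ faces. A balanced separator may need $\Omega(\sqrt n)$ vertices, so merely writing down the weights for all sources takes $\Omega(n^{3/2})$ time. Zheng and Prigan have therefore reached the limit of this approach.

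\hd{Our result.}
We use a single farthest-site diagram, in which every vertex is a site. To do so we must drop the requirement that the sites lie on a few faces.

\begin{theorem}\label{thm:far}
A directed planar graph with $n$ vertices, real arc lengths and no negative cycles can be preprocessed in $n^{1+o(1)}$ time so that the following holds. Given any nonempty set $S$ of vertices and weights $\wt\colon S\to\mathbb R$, one can build in $|S|\,n^{o(1)}$ time a data structure that, for any vertex $v$, returns $\max_{a\in S}\{\wt(a)+d(a,v)\}$ and a site attaining it in $n^{o(1)}$ time. All the algorithms are deterministic.
\end{theorem}

\begin{theorem}\label{thm:diam}
The diameter, the radius and all eccentricities of a directed planar graph with $n$ vertices, real arc lengths and no negative cycles can be computed deterministically in $n^{1+o(1)}$ time, together with a farthest vertex from every vertex.
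\end{theorem}

The proof is a reduction to exact distance oracles, which Mozes and Prigan~\cite{MP} recently showed how to construct in $n^{1+o(1)}$ time. The algorithm of Theorem~\ref{thm:diam} builds polylogarithmically many such oracles, on planar graphs of size $O(n)$, and spends $n\,2^{O(\sqrt{\log n\log\log n})}$ additional time. Unlike the algorithms of~\cite{Cabello,GKMSW}, it does not compute sums of distances, so we obtain no new bound for the median or the Wiener index.

\subsection{The diameter algorithm}

Reverse all arcs, and apply Theorem~\ref{thm:far} with every vertex as a site of weight zero. A query at $v$ returns the eccentricity of $v$ in the original graph and a vertex that attains it. The preprocessing, the construction and the $n$ queries take $n^{1+o(1)}$ time in total, which proves Theorem~\ref{thm:diam}. The rest of the paper proves Theorem~\ref{thm:far}.

\subsection{A high-level description of the data structure}

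\hd{The structure of the diagram.}
The \emph{bisector} of sites $a$ and $b$ consists of the arcs $xy$ with $f_a(x)<f_b(x)$ and $f_b(y)<f_a(y)$. It is a cycle in the dual graph. A third site $c$ \emph{conflicts} with such an arc if $f_c(x)>f_a(x)$ and $f_c(y)>f_b(y)$. The \emph{Voronoi edges} of a set $R$ of sites are the maximal parts of its bisectors with which no site of $R$ conflicts. We prove that there are at most $7|R|$ of them. The vertices that have a given farthest site $a$ need not induce a connected subgraph, so the usual argument does not apply. What is connected is a certain subgraph of the cotree of the shortest-path tree of $a$. See Section~\ref{sec:structure}.

\hd{Finding the farthest site.}
We take a small $\varepsilon$-net $R\subseteq S$ and cut its Voronoi edges into about $|R|$ segments, each in conflict with a small fraction of $S$. Given a query $v$, we find its farthest site $a$ in $R$ by brute force. The shortest path from $a$ to $v$ uses an arc of one of the segments, and every site that is farther from $v$ than $a$ conflicts with that arc. We can therefore recurse on the conflict list of one segment. See Section~\ref{sec:query}.

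\hd{Three arbitrary sites.}
To build the conflict lists we must find the part of a bisector with which a given site conflicts. This part is an interval, and its ends are the trichromatic faces of a nearest-site diagram of three sites. For each face that we need, and any edge outside the relevant shortest-path tree, it is easy to tell on which side of the edge's fundamental cycle the face lies. See Section~\ref{sec:tri}.

\hd{Searching in trees that are never built.}
A centroid search in the cotree would now find the face, but we cannot afford to build the $n$ cotrees. We show that all of them can be searched after $n^{1+o(1)}$ preprocessing. Each vertex stores only coarse versions of its own cotree, and passes the rest of a search to one of its descendants (Section~\ref{sec:cotree}). This rests on binary search along arbitrary shortest paths, which we obtain from the distance oracle (Section~\ref{sec:paths}).

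\subsection{Discussion of the relation to earlier work}

The use of Voronoi diagrams for the planar diameter is due to Cabello~\cite{Cabello}. From Gawrychowski et al.~\cite[Sections 4 and 5]{GKMSW} we take the ordering of all arcs by a traversal of a shortest-path tree, the fact that a third site cuts a single interval out of a bisector, and the idea of reaching that interval along a cotree path. Mozes and Prigan~\cite{MP} find trichromatic faces without precomputing bisectors, for sites on a common face. To do so they search coarse trees and cotrees at the levels of a recursive division. Section~\ref{sec:cotree} is in the same spirit, but it applies to every source in the whole graph, and it treats their oracle as a black box. We do not use the pseudoline envelopes of~\cite{ZP}.

Farthest-site diagrams have been studied in the abstract setting~\cite{MMR}, where they are trees of linear size, and on polyhedral surfaces~\cite{AKOV}, which are the closest continuous counterpart of our setting. The recursion in Section~\ref{sec:query} follows Clarkson's closest-point structure~\cite{Clarkson} and Matou\v{s}ek's shallow cuttings~\cite{Mat92}. It attaches conflicts to Voronoi edges as in~\cite{KMM}, and counts them by the method of Clarkson and Shor~\cite{CS}. The new ingredients are the search in the cotree of an arbitrary source, and a discrete farthest-site diagram to which these geometric methods apply.

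\section{Preliminaries}\label{sec:prelims}

\hd{Planar embedded graphs.}
Every edge consists of two opposite arcs $e$ and $\bar e$, whose lengths may differ. The faces to the left and right of $e$ are $\lft(e)$ and $\rgt(e)$. For a vertex set $X$, an \emph{$X$-arc} is an arc with its tail in $X$. It \emph{leaves} $X$ if its head is not in $X$. The duals of the edges outside a spanning tree $T$ form a spanning tree $T^*$ of the dual graph, the \emph{cotree}. We identify its nodes with faces and its edges with non-tree edges. Deleting an edge splits $T^*$ into two \emph{sides}, which consist of the faces on the two sides of that edge's fundamental cycle in $T$. Both arcs of an edge of $T$ are called \emph{tree arcs}.

\hd{Distance oracles.}
We use the following construction of the oracle of~\cite{JACM}.

\begin{theorem}[Mozes and Prigan~{\cite[Theorem 1.1]{MP}}]\label{thm:oracle}
Given a directed planar graph with $n$ vertices and nonnegative arc lengths, one can build in $n^{1+o(1)}$ time a data structure that returns the exact distance between any two vertices in $\log^{2+o(1)}n$ time.
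\end{theorem}

As is usual for shortest paths, the algorithms here, including the oracle, handle lengths by additions, subtractions and comparisons of unit cost. Lengths may therefore be vectors of constant dimension, compared lexicographically, as in the perturbation~\cite{EFL} that~\cite{MP} itself uses. The coordinates that we add are integers of $O(\log n)$ bits. For integer inputs the vectors can simply be packed into integers.

\hd{Assumptions.}
We work with a graph $G=(V,E)$, where $n=|V|$ exceeds a suitable constant, and with sites, that satisfy the following.
\begin{itemize}
\item[(A1)] $G$ is a simple plane triangulation of bounded degree.
\item[(A2)] Arc lengths are positive and shortest paths are unique.
\item[(A3)] For distinct sites $a,b$ we have $f_a(a)<f_b(a)$, and $f_a(x)\ne f_b(x)$ for every vertex $x$.
\end{itemize}
These can be enforced in $\tilde O(n)$ time, before the sites are known, while the graph grows by a constant factor. First make the lengths nonnegative with a price function~\cite{FR}. This changes $d(a,v)$ by a term that depends only on $a$, which we absorb in $\wt(a)$, and a term that depends only on $v$. Remove loops and redundant parallel arcs, and add \emph{artificial} arcs to get a simple triangulation with both arcs on every edge. Replace each vertex by a cycle of copies, one for each incident edge, with length zero in both directions. The result is cubic and 3-connected, so triangulating every face by a zigzag of artificial edges gives (A1). Finally, for each original vertex $v$, put a new vertex $v^\circ$ in a triangle formed by copies of $v$. Join it to the three corners by arcs of length zero whose reverses are artificial. As a site, $v$ is represented by $v^\circ$. As a query, it is represented by any of its copies.

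Following~\cite{EFL}, choose integers $\zeta(e)=-\zeta(\bar e)$ that sum to $1$ counterclockwise around every bounded face. They are found by peeling the leaves of a dual spanning tree. Give each artificial arc the length $(1,0,1,\zeta(e))$, and each other arc, of length $\ell$, the length $(0,\ell,1,\zeta(e))$. The first coordinate of the distance from a site to a query vertex is positive exactly when the original distance is infinite. Otherwise the second coordinate is the original distance. If two shortest paths had the same ends, a minimal such pair would form a simple cycle. Their $\zeta$-sums would differ by the number of enclosed faces, a contradiction. This gives (A2). The weight of a site becomes $(0,\wt(a),0,0)$. Every arc entering $a^\circ$ is artificial, so the first part of (A3) holds for all weights. For the second part, append the index of the site to its weight as a last coordinate.

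We write $\pi(u,v)$ for the shortest path from $u$ to $v$, and $T_q$ for the shortest-path tree rooted at $q$. A vertex $y$ lies on $\pi(u,v)$ if and only if $d(u,y)+d(y,v)=d(u,v)$. A \emph{subtree} of $T_q$ is a vertex set $X$ for which $T_q[X]$ is connected.

\hd{Tours.}
Let $\sigma(e)$ be the arc that follows $e$ clockwise around its tail. In the \emph{tour} of $T_q$, a tree arc $e$ is followed by $\sigma(\bar e)$, and a non-tree arc $e$ by $\sigma(e)$. This is the walk around $T_q$, and it lists all arcs of $G$ in one cyclic sequence. We write $[e,e']_q$ for the cyclic interval from $e$ to $e'$, and $(e,e']_q$ for the same interval without $e$. We use three standard facts.
\begin{itemize}
\item[(T1)] The faces $\lft(e)$, read along the tour from any starting point, form a depth-first walk of $T_q^*$. The walk crosses $e$ just after each non-tree arc $e$, and stays in place after a tree arc. In particular, for a non-tree arc $e$, we have $t\in(e,\bar e]_q$ if and only if $\lft(t)$ is on the same side of $e$ as $\rgt(e)$.
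\item[(T2)] If $X$ is a subtree of $T_q$, the cyclic order of the $X$-arcs depends only on the tree $T_q[X]$. The arcs leaving $X$ appear in their clockwise order around the vertex obtained by contracting $T_q[X]$. The arcs that are not $X$-arcs come in \emph{blocks}: each tree arc leaving $X$ is followed immediately by all the arcs whose tails lie beyond it in the tree.
\item[(T3)] If in addition $V\setminus X$ is nonempty and connected in $G$, the arcs leaving $X$ form a simple dual cycle, in tour order. That is, $\rgt(e)=\lft(e')$ for consecutive such arcs $e,e'$.
\end{itemize}

\hd{Bisectors.}
For distinct sites $a,b$, let $N(a,b)=\{x\in V: f_a(x)<f_b(x)\}$. Let $\tau(a,b)$ be the subgraph of $T_a^*$ formed by the faces and the non-tree edges that have a vertex in $N(b,a)$.

\begin{lemma}\label{lem:subtree}
The set $N(a,b)$ is a subtree of $T_a$ that contains $a$. The graph $\tau(a,b)$ is connected.
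\end{lemma}
\begin{proof}
We have $a\in N(a,b)$ by (A3). If $x\in N(a,b)$ and $y$ is on $\pi(a,x)$, then
\[f_a(y)=f_a(x)-d(y,x)<f_b(x)-d(y,x)\le f_b(y).\]
This proves the first claim. By symmetry, $N(b,a)$ is connected in $G$. An edge of $T_a^*$ outside $\tau(a,b)$ has both endpoints in $N(a,b)$, so its whole fundamental cycle lies in $N(a,b)$. Hence $N(b,a)$, and with it every face of $\tau(a,b)$, lies on one side of this cycle. So no such edge separates two nodes of $\tau(a,b)$ in $T_a^*$.
\end{proof}

The \emph{bisector} $\beta(a,b)$ is the cyclic sequence of the arcs leaving $N(a,b)$, in the order of the tour of $T_a$. By (T3) it is a simple dual cycle, and the successor or predecessor of one of its arcs is found by inspecting one triangle. A site $c$ \emph{conflicts} with the arc $xy$ of $\beta(a,b)$ if
\[ f_c(x)>f_a(x)\qquad\text{and}\qquad f_c(y)>f_b(y). \]
Neither $a$ nor $b$ conflicts with it. Reversing the arcs of $\beta(a,b)$ gives the arcs of $\beta(b,a)$, with the same conflicts.

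\hd{Recursive divisions.}
We need only the following consequence of planar separators.

\begin{lemma}\label{lem:division}
In $n\,2^{O(\sqrt{\log n})}$ time one can compute sets $V=W_0\supseteq W_1\supseteq\dots\supseteq W_h=\emptyset$, where $h=O(\sqrt{\log n})$, and explicit lists $L_i(q)\subseteq W_i$ for all $i<h$ and $q\in W_i$, with the following property. The list $L_i(q)$ contains $q$ and every vertex of $W_i$ that is joined to $q$ by a path with no interior vertex in $W_{i+1}$.
\end{lemma}
\begin{proof}
Let $\rho=2^{\lceil\sqrt{\log n}\rceil}$ and $h=\lceil\log_\rho n\rceil$. A recursive $r$-division~\cite{F87,KMS}, computable in $\tilde O(n)$ time, gives partitions $\mathcal P_0,\dots,\mathcal P_h$ of $E$ into pieces. Here $\mathcal P_0$ consists of the single edges, $\mathcal P_h=\{E\}$, and each piece of $\mathcal P_{i+1}$ is a union of $O(\rho)$ pieces of $\mathcal P_i$. Each piece of $\mathcal P_i$ has $O(\rho^{i/2})$ boundary vertices, meaning vertices shared with other pieces of $\mathcal P_i$.

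Let $W_i$ be the set of all boundary vertices of $\mathcal P_i$. Let $L_i(q)$ consist of the vertices of $W_i$ in the $O(1)$ pieces of $\mathcal P_{i+1}$ that contain $q$. A path with no interior vertex in $W_{i+1}$ stays in one piece of $\mathcal P_{i+1}$, which gives the property. Since $|L_i(q)|=O(\rho^{1+i/2})$ and $|W_i|\le 2^{O(h)}\rho^{h-i/2}$, the lists have total size $n\,2^{O(\sqrt{\log n})}$.
\end{proof}

\section{Searching along shortest paths}\label{sec:paths}

In this section we extend the distance oracle so that it supports binary search on any shortest path, and comparisons in any tour. Put $\kappa=\lceil4\ln n\rceil+2$.

\begin{lemma}\label{lem:list}
Any set $Z\subseteq V$ can be preprocessed in $\Oh(n)$ time so that, given $u$ and $v$, one can in $\tilde O(1)$ time count the vertices of $Z$ on $\pi(u,v)$, and list them if there are at most $\kappa+1$.
\end{lemma}
\begin{proof}
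Given integer labels on the vertices, append the label of $y$ to the length of every arc $xy$ as a new last coordinate. By (A2) the shortest paths do not change. An oracle for the new lengths therefore gives the sum of the labels on any shortest path.

Number the vertices $1,\dots,n$. For each of the first $\lceil(\kappa+1)^2\log_2 n\rceil$ primes $p$ and each residue $j$ modulo $p$, build two such oracles. One counts the vertices of $Z$ on the path whose numbers are congruent to $j$, and the other sums these numbers. This is $\tilde O(1)$ oracles in all. The counts for any one prime give the total count. If the total is at most $\kappa+1$, then one of the primes divides none of the pairwise differences of the numbers. For this prime all counts are at most one, and the sums identify the vertices.
\end{proof}

\begin{lemma}\label{lem:chain}
In $\Oh(n)$ time one can compute sets $V=Z_0\supseteq Z_1\supseteq\dots\supseteq Z_l=\emptyset$, where $l=O(\log^2 n)$, such that every shortest path that avoids $Z_{j+1}$ has fewer than $\kappa$ vertices in $Z_j$.
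\end{lemma}
\begin{proof}
We refine the chain of Lemma~\ref{lem:division}. Suppose that $W_{i+1}\subsetneq Z_j\subseteq W_i$, and put $Y=Z_j\setminus W_{i+1}$. For every $u\in Y$ and $v\in L_i(u)$, use Lemma~\ref{lem:list} to test whether $Z_j\cap\pi(u,v)$ is a $\kappa$-element subset of $Y$. If it is, record it. At most $n^2$ sets are recorded, and their total size is $\Oh(n)$.

Compute a hitting set $H\subseteq Y$ for the recorded sets greedily. If no set was recorded, then $H=\emptyset$. Otherwise $|Y|\ge\kappa$, and each chosen vertex hits at least a $\kappa/|Y|$ fraction of the remaining sets. Hence $|H|\le(|Y|/\kappa)(2\ln n+1)\le|Y|/2$. Set $Z_{j+1}=W_{i+1}\cup H$. After $O(\log n)$ such rounds we reach $W_{i+1}$, and move to the next $i$.

Suppose that a shortest path avoids $Z_{j+1}$ and has at least $\kappa$ vertices in $Z_j$. Let $u$ be the first of them and $v$ the $\kappa$-th. The subpath $\pi(u,v)$ avoids $W_{i+1}$, so $v\in L_i(u)$ and $Z_j\cap\pi(u,v)$ was recorded. Then the path meets $H$, a contradiction.
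\end{proof}

\begin{lemma}\label{lem:path}
After $\Oh(n)$ preprocessing, the following operations are supported.
\begin{enumerate}
\item[(i)] \emph{Path search.} Given $u$, $v$ and a predicate that holds exactly on a nonempty proper prefix of the vertices of $\pi(u,v)$, find the arc of the path that leaves this prefix. This takes $\tilde O(1)$ time and evaluations of the predicate.
\item[(ii)] \emph{Order query.} Given $q$ and three arcs, find their cyclic order in the tour of $T_q$. This takes $\tilde O(1)$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Apply Lemma~\ref{lem:list} to every $Z_j$ during preprocessing. For $j=l-1,\dots,0$ we shrink the path, keeping the predicate true at $u$ and false at $v$. At the start of round $j$ the interior of $\pi(u,v)$ avoids $Z_{j+1}$, so we can list its fewer than $\kappa$ vertices in $Z_j$. Sort them, together with $u$ and $v$, by distance from $u$. Replace $u,v$ by the two consecutive vertices between which the predicate changes. The new interior avoids $Z_j$. After round $0$ the path is a single arc.

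(ii) Start the tour at a fixed arc out of $q$. It suffices to compare two distinct arcs $e,e'$ in the resulting linear order. Let $x,x'$ be their tails. Their lowest common ancestor $z$ in $T_q$ is the last vertex of $\pi(q,x)$ that lies on $\pi(q,x')$, so (i) finds it. Let $g$ be the first arc of $\pi(z,x)$, or $e$ if $x=z$, and define $g'$ likewise. These arcs, and the parent of $z$, are also found by (i). If $g=g'$, then one of $e,e'$ is $g$ itself, and it comes first. Otherwise $e,e'$ are ordered as $g,g'$ are, clockwise around $z$. This order starts just after the arc to the parent of $z$, or at the fixed arc if $z=q$.
\end{proof}

From now on, a \emph{step} is an elementary operation, a distance query, an order query, or a path search whose predicate uses $O(1)$ distance queries. A step takes $\tilde O(1)$ time.

\section{Searching in cotrees}\label{sec:cotree}

Suppose that a face of $G$ is hidden. A \emph{side query} for $T_q$ names an edge of $T_q^*$ and is told on which side of it the hidden face lies. This section proves the following.

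\begin{theorem}\label{thm:cotree}
After $\Oh(n)$ preprocessing, for any vertex $q$, a hidden face can be found with $2^{O(\sqrt{\log n})}$ steps and side queries for $T_q$.
\end{theorem}

A face is the hidden one if and only if, for each of its at most three edges in $T_q^*$, the hidden face is on its side. Candidates can thus be verified, and it is enough to produce a short list of them.

It is convenient to hide an arc $t$, the hidden face being $\lft(t)$. By (T1), a side query then asks whether $t\in(e,\bar e]_q$. A \emph{finder} for an interval $J$ of the tour of $T_q$ is a procedure that makes side queries for $T_q$ and outputs a list of arcs. The list must contain the hidden arc whenever that arc is in $J$. The finder has \emph{cost} $\gamma$ if its steps, side queries and output arcs number at most $\gamma$ in total, whatever answers it receives. Finders call other finders, to which they store pointers.

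\subsection{Concatenating intervals}

\begin{lemma}\label{lem:concat}
Let an interval $J$ of the tour of $T_q$, possibly the whole tour, be split into consecutive intervals $J_1,\dots,J_k$, each with a finder of cost $\gamma$. In $O(k(\gamma+\log n))$ steps one can build a finder for $J$ of cost $O(\gamma+\log n)$.
\end{lemma}
\begin{proof}
Let $e_j$ be the first arc of $J_j$, let $e_{k+1}$ be the arc that follows $J_k$, and put $\phi_j=\lft(e_j)$. Root $T_q^*$ at $\phi_1$. For $j\le k$, let $\mu_j$ be the lowest common ancestor of $\phi_j$ and $\phi_{j+1}$.

We first compute $\mu_j$. For any cotree edge, $\mu_j$ is on the side that contains at least two of $\phi_1,\phi_j,\phi_{j+1}$. So by (T1) we can answer side queries about $\mu_j$ ourselves, using order queries. The walk of (T1) passes through $\mu_j$ on its way from $\phi_j$ to $\phi_{j+1}$. Hence either $\mu_j=\phi_{j+1}$, or $\mu_j=\lft(t)$ for some $t\in J_j$. Running the finder for $J_j$ and verifying the candidates gives $\mu_j$ in $O(\gamma)$ steps.

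Mark all the faces $\phi_j$ and $\mu_j$. Since the $\phi_j$ are in depth-first order, every node that has some $\phi_j$ in each of two child subtrees is one of the $\mu_j$. The marked set is therefore closed under lowest common ancestors. It follows that each component of unmarked nodes of $T_q^*$ has at most two neighbors, one above it and at most one below it.

Contract every edge of $T_q^*$ that is not incident to a marked face. The resulting tree $D$ has $O(k)$ nodes. Each is either a marked face, of degree at most $3$, or an unmarked component, of degree at most $2$. To build $D$, sort the arcs of its edges along the tour, where by (T1) opposite arcs nest like parentheses. Consecutive arcs $g,g'$ in this order delimit a \emph{gap} $(g,g']_q$. The left faces of all arcs in a gap belong to one node of $D$, and the number of gaps of a node equals its degree. A gap of an unmarked node contains none of $e_1,\dots,e_{k+1}$. So it either lies in a single $J_j$, which we record, or is disjoint from $J$. We also compute a decomposition of $D$ by centroid edges.

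The finder for $J$ uses this decomposition to locate the node of $D$ that contains $\lft(t)$, with $O(\log n)$ side queries. If the node is a marked face, it outputs the three arcs that have this face on their left. Otherwise it runs the finders of the at most two intervals $J_j$ recorded for the node.
\end{proof}

\subsection{Moving the source}

We next show how a search in the tour of $T_q$ is passed to a descendant of $q$.

\begin{lemma}\label{lem:project}
Let $X$ be a subtree of $T_z$ that contains $z$, with membership decidable by $O(1)$ distance queries, and let the hidden arc $t$ be an $X$-arc. Let $g\ne g'$ be arcs, each with an endpoint outside $X$. In $O(1)$ steps one can either decide whether $t\in(g,g']_z$, or find distinct arcs $\hat g,\hat g'$ leaving $X$ such that $t\in(g,g']_z$ if and only if $t\in(\hat g,\hat g']_z$.
\end{lemma}
\begin{proof}
If $g$ is an $X$-arc, put $\hat g=g$. Otherwise let $\hat g$ be the arc by which the path from $z$ to the tail of $g$ leaves $X$, found by a path search. In both cases $\hat g$ leaves $X$, and by (T2) it is the last $X$-arc at or before $g$ in the tour. Define $\hat g'$ in the same way. If $\hat g\ne\hat g'$, the two intervals in the statement contain the same $X$-arcs. If $\hat g=\hat g'$, read the tour starting at $\hat g$. The interval $(g,g']_z$ contains no $X$-arc if $g$ comes before $g'$, and contains all of them otherwise.
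\end{proof}

\begin{lemma}\label{lem:transfer}
Let $z\ne q$, let $X$ consist of $z$ and its descendants in $T_q$, and let the hidden arc $t$ be an $X$-arc. The $X$-arcs have the same cyclic order in the tours of $T_q$ and $T_z$. With $O(1)$ steps and side queries for $T_q$ one can
\begin{enumerate}
\item[(i)] decide whether $t\in(g,g']_z$, for any arcs $g\ne g'$ that each have an endpoint outside $X$;
\item[(ii)] answer any side query for $T_z$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $x\in X$, the path $\pi(z,x)$ is a suffix of $\pi(q,x)$. Hence $T_q[X]=T_z[X]$, and (T2) gives the first claim. Also by (T2), the $X$-arcs form one interval of the tour of $T_q$, which ends with the arc $p$ from $z$ to its parent. Order them linearly along this interval.

For any arc $e$ leaving $X$ we can decide whether $t$ comes after $e$ in this order. If $e=p$, it does not. Otherwise $e$ is a non-tree arc of $T_q$ and $\bar e$ is outside the interval. Then $t$ comes after $e$ exactly when $t\in(e,\bar e]_q$, which is a side query. Two such comparisons and an order query decide whether $t\in(\hat g,\hat g']_z$, for distinct arcs $\hat g,\hat g'$ leaving $X$. Together with Lemma~\ref{lem:project} this proves (i).

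For (ii), let $e$ be a non-tree arc of $T_z$. If it has an endpoint outside $X$, apply (i) to $e$ and $\bar e$. Otherwise it is also a non-tree arc of $T_q$, and $t\in(e,\bar e]_z$ if and only if $t\in(e,\bar e]_q$.
\end{proof}

If $t$ is not an $X$-arc, these procedures may answer incorrectly, but they obey the same bounds. Thus a finder of cost $\gamma$ for the whole tour of $T_z$ yields a finder of cost $O(\gamma)$ for any interval of $X$-arcs in the tour of $T_q$.

To avoid circularity in the construction, we also need a version that uses only parts of the tour of $T_z$. Call an arc \emph{$i$-local} for $z$ if the shortest path from $z$ to its tail contains no vertex of $W_i\setminus\{z\}$. The \emph{$i$-local intervals} of $z$ are the maximal intervals of such arcs in the tour of $T_z$. If all arcs are $i$-local, the whole tour is the only such interval.

\begin{lemma}\label{lem:descend}
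Let $J$ be an interval of the tour of $T_q$. Suppose that, for every tail $x$ of an arc of $J$, the last vertex of $W_i$ on $\pi(q,x)$ is the same given vertex $z$. Suppose also that the $i$-local intervals of $z$ are stored in tour order, each with a finder of cost $\gamma$. In $O(\log n)$ steps one can build a finder for $J$ of cost $O(\gamma+\log n)$.
\end{lemma}
\begin{proof}
Every arc of $J$ is $i$-local for $z$. If $z=q$, then $J$ lies in one $i$-local interval, and we use its finder. So let $z\ne q$, and define $X$ as in Lemma~\ref{lem:transfer}. Write $J=[e,e']_q$ and put $J'=[e,e']_z$. The $X$-arcs in $J'$ are exactly the arcs of $J$.

Call an arc a \emph{stopper} if it is not $i$-local for $z$ but its predecessor in the tour of $T_z$ is. Let $g_1,\dots,g_k$ be the stoppers in $J'$, in order. They form a range of the stored cyclic list, and binary search finds its ends. They are not in $J$, so their tails are outside $X$. By Lemma~\ref{lem:transfer}(i), the finder can therefore test whether $t\in(g_1,g_j]_z$, for any $j\ge2$.

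The finder uses binary search to find the least such $j$. If there is one, $t$ is in the unique $i$-local interval between $g_{j-1}$ and $g_j$. If there is none, then $[e,t]_z$ or $[t,e']_z$ contains no stopper, so $t$ is in the $i$-local interval of $e$ or in that of $e'$. The finder runs the finders of these one or two intervals, and answers their side queries by Lemma~\ref{lem:transfer}(ii).
\end{proof}

\subsection{Building the finders}

\begin{proof}[Proof of Theorem~\ref{thm:cotree}]
For $i<h$ and $q\in W_i$, cut the tour of $T_q$ after every arc that has an endpoint in $L_i(q)$. This gives $O(|L_i(q)|)$ intervals, the \emph{$i$-atoms} of $q$, which we find by sorting. Within an atom, the tails of consecutive arcs are equal or are joined by a tree edge that avoids $L_i(q)$. So the set $Q=L_i(q)\cap\pi(q,x)$ is the same for all tails $x$ in the atom. There are two kinds of atoms.

An atom is \emph{far} if $Q$ contains a vertex $z\in W_{i+1}\setminus\{q\}$. All its tails are then in the subtree of $T_q$ rooted at $z$, and none of its arcs is $(i+1)$-local for $q$.

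Otherwise the atom is \emph{near}. In this case the paths $\pi(q,x)$ avoid $W_{i+1}\setminus\{q\}$, since the first such vertex on a path would be in $L_i(q)$. So all arcs of the atom are $(i+1)$-local for $q$. Moreover $W_i\cap\pi(q,x)=Q$, so these paths have the same last vertex $z$ in $W_i$.

One scan of the sorted arcs, which keeps $Q$ and $Q\cap W_{i+1}$ on stacks, classifies the atoms and finds the vertices $z$. We now build finders in two passes.

The first pass builds finders for the $i$-local intervals of all vertices of $W_i$, for increasing $i$. The $0$-local arcs of a vertex are its $O(1)$ outgoing arcs, and a finder just outputs them. Given the finders of level $i<h$, Lemma~\ref{lem:descend} gives a finder for every near $i$-atom of every $q\in W_i$. Each $(i+1)$-local interval of $q$ is a concatenation of near $i$-atoms, so Lemma~\ref{lem:concat} gives the finders of level $i+1$.

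The second pass builds a finder for the whole tour of every $q\in W_i\setminus W_{i+1}$, for $i=h-1,\dots,0$. The near $i$-atoms of $q$ already have finders. A far $i$-atom gets one by Lemma~\ref{lem:transfer} from the finder for the whole tour of $T_z$, which exists because $z\in W_{i+1}$. Lemma~\ref{lem:concat} joins all the atoms.

Each of the $2h$ rounds raises the largest cost from $\gamma$ to $O(\gamma+\log n)$. All costs are therefore $2^{O(h)}\log n=2^{O(\sqrt{\log n})}$. The construction takes $2^{O(\sqrt{\log n})}$ steps per atom, and by Lemma~\ref{lem:division} there are $n\,2^{O(\sqrt{\log n})}$ atoms. To find a hidden face, run the finder for the whole tour of $T_q$ and verify the left faces of the arcs it outputs.
\end{proof}

\section{Computing Voronoi vertices of three arbitrary sites}\label{sec:tri}

For distinct sites $a,b,c$, let $I_{ab}(c)$ be the set of arcs of $\beta(a,b)$ with which $c$ conflicts.

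\begin{theorem}\label{thm:tri}
The set $I_{ab}(c)$ is empty, or is all of $\beta(a,b)$, or is a proper interval of $\beta(a,b)$. After $\Oh(n)$ preprocessing of $G$, given any three weighted sites, one can determine in $2^{O(\sqrt{\log n})}$ time which case holds, and in the third case find the first and last arcs of the interval.
\end{theorem}

Let $A,B,C$ be the cells of $a,b,c$ in the nearest-site diagram of these three sites. For example, $A=N(a,b)\cap N(a,c)$. By Lemma~\ref{lem:subtree}, each cell contains its site and is a subtree of that site's shortest-path tree. By definition, $I_{ab}(c)$ is the set of arcs from $A$ to $B$. We first find one such arc.

\begin{lemma}\label{lem:adjacent}
In $2^{O(\sqrt{\log n})}$ steps one can find an arc from $A$ to $B$, or determine that there is none.
\end{lemma}
\begin{proof}
Consider the connected subgraphs $\tau(c,a)$ and $\tau(c,b)$ of $T_c^*$. If there is an arc from $A$ to $B$, its faces belong to both. Conversely, a face that belongs to both has vertices $x\in N(a,c)$ and $y\in N(b,c)$, and the paths $\pi(a,x)$ and $\pi(b,y)$ avoid $C$. If $x\in B$, a path search on $\pi(a,x)$ finds an arc from $A$ to $B$. If $y\in A$, a path search on $\pi(b,y)$ finds the reverse of such an arc. Otherwise $xy$ is such an arc. So it suffices to find a common face, if one exists.

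Choose faces $\phi_a$ and $\phi_b$ incident to $a$ and $b$, so that $\phi_a\in\tau(c,a)$ and $\phi_b\in\tau(c,b)$. Let $\phi$ be the node of $\tau(c,a)$ closest to $\phi_b$ in $T_c^*$. If there is a common face, the path to it from $\phi_b$ lies in $\tau(c,b)$ and passes through $\phi$. Hence $\phi$ is a common face too.

We can answer side queries about $\phi$ in $O(1)$ steps. For an edge of $\tau(c,a)$, the face $\phi$ is on the side of $\phi_b$. For any other edge of $T_c^*$, it is on the side of $\phi_a$. So Theorem~\ref{thm:cotree} finds $\phi$, and we test whether it belongs to $\tau(c,b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tri}]
Apply Lemma~\ref{lem:adjacent} to each pair of cells. If $A$ and $B$ are not adjacent, $I_{ab}(c)$ is empty. Suppose that $A$ and $C$ are not adjacent. The set $N(a,b)$ is connected and satisfies $A\subseteq N(a,b)\subseteq A\cup C$, so it equals $A$. Every arc leaving it enters $B$, and so $I_{ab}(c)=\beta(a,b)$. By symmetry the same holds if $B$ and $C$ are not adjacent.

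In the remaining case $B\cup C$ is connected, and we know arcs $e_B$ and $e_C$ from $A$ into $B$ and into $C$. Consider the arcs leaving $A$ in the order of the tour of $T_a$. No four of them have heads in $B,C,B,C$ in this order. Otherwise, after contracting $T_a[A]$, paths inside $B$ and inside $C$ would close two cycles that meet only at the contracted vertex and cross there. So the arcs into $B$ are consecutive among the arcs leaving $A$, and so are the arcs into $C$. Let $t$ and $t'$ be the first arcs of these two groups, respectively.

Let $e\in\beta(a,b)\setminus I_{ab}(c)$. Either $e$ goes from $A$ to $C$, or its tail $x$ is in $N(a,b)\setminus A$. In the latter case $\pi(a,x)$ avoids $B$, so $e$ is in the block that follows a tree arc from $A$ to $C$. In neither case does $e$ lie between the first and last arcs of $I_{ab}(c)$. Thus $I_{ab}(c)$ is an interval of $\beta(a,b)$.

To find $t$, list the arcs leaving $A$ starting at $e_C$. Their heads read $C\cdots C\,B\cdots B\,C\cdots C$, where the last part may be empty. So $t$ is at or before an arc $g$ of this list if and only if $g$ enters $B$ or $g$ comes after $e_B$. Hence $O(1)$ steps decide whether $t\in(\hat g,\hat g']_a$, for any distinct arcs $\hat g,\hat g'$ leaving $A$. By Lemma~\ref{lem:project}, we can answer a side query for $T_a$ about $\lft(t)$ whenever the queried edge has an endpoint outside $A$. If both endpoints are in $A$, so is the whole fundamental cycle. The connected set $B\cup C$ then lies on one side of it, and $\lft(t)$ is on the same side as $\lft(e_B)$.

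Theorem~\ref{thm:cotree} now finds $\lft(t)$, and symmetrically $\lft(t')$. These are the trichromatic faces. The first arc of $I_{ab}(c)$ is the arc from $A$ to $B$ that has $\lft(t)$ on its left. By (T3), the last arc is the one that has $\lft(t')$ on its right. The two faces are distinct by (T3), so the interval is proper.
\end{proof}

\section{The structure of farthest-site Voronoi diagrams}\label{sec:structure}

Let $R$ be a set of at least two sites. For distinct $a,b\in R$, an arc of $\beta(a,b)$ is \emph{free} (for $R$) if no site of $R$ conflicts with it. A \emph{Voronoi edge} of $R$ is an ordered pair $(a,b)$ together with a maximal interval of free arcs of $\beta(a,b)$. It is \emph{closed} if it is the whole bisector, and \emph{open} otherwise. One arc of $G$ may lie in Voronoi edges of many different pairs.

The first lemma explains how Voronoi edges are used for queries.

\begin{lemma}\label{lem:walk}
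Let $v$ be a vertex, and let $a\in R$ maximize $f_a(v)$. There are a site $b\in R\setminus\{a\}$ and a free arc $e\in\beta(a,b)$ such that every site $c$ with $f_c(v)>f_a(v)$ conflicts with $e$. They can be found in $\tilde O(|R|)$ time.
\end{lemma}
\begin{proof}
The union of the sets $N(a,c)$ over $c\in R\setminus\{a\}$ is a subtree of $T_a$ that contains $a$ but not $v$. A path search finds the arc $e=xy$ by which $\pi(a,v)$ leaves it. Among the sites $b\in R$ with $f_b(x)>f_a(x)$, choose the one with the largest $f_b(y)$. Since $y\notin N(a,b)$, we have $e\in\beta(a,b)$, and $e$ is free by the choice of $b$.

If $f_c(v)>f_a(v)$, then all of $\pi(a,v)$ lies in $N(a,c)$. Hence $f_c(x)>f_a(x)$ and $f_c(y)>f_a(y)>f_b(y)$.
\end{proof}

The rest of this section bounds the size of the diagram.

\begin{theorem}\label{thm:linear}
The set $R$ has at most $7|R|$ Voronoi edges.
\end{theorem}

Let $\xi$ be a vertex, an edge or a face of $G$. A site $b$ \emph{dominates} $a$ on $\xi$ if $f_b>f_a$ at every vertex of $\xi$. Let $M(\xi)$ be the set of sites of $R$ that no site of $R$ dominates on $\xi$. If $\xi$ is a vertex, then $|M(\xi)|=1$.

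\begin{lemma}\label{lem:euler}
Summing over all vertices $v$, edges $e$ and faces $\phi$ of $G$, we have
\[\sum_v|M(v)|-\sum_e|M(e)|+\sum_\phi|M(\phi)|\le|R|.\]
\end{lemma}
\begin{proof}
We show that each site $a$ contributes at most $1$. By (A3), $a\notin M(a)$. Pair every other vertex $y$ with the edge $xy$ to its parent in $T_a$. By Lemma~\ref{lem:subtree}, a site dominates $a$ on $xy$ if and only if it dominates $a$ on $y$. So the contributions of the vertices and of the edges of $T_a$ cancel.

A face or a non-tree edge $\xi$ has $a\in M(\xi)$ exactly when it belongs to $\tau(a,b)$ for every $b\in R\setminus\{a\}$. An intersection of connected subgraphs of the tree $T_a^*$ is empty or is a tree. Its number of nodes minus its number of edges is therefore $0$ or $1$.
\end{proof}

For an edge $xy$, sort $M(xy)$ by increasing value at $x$. The values at $y$ then decrease. We call this list, read in either direction, the \emph{staircase} of the edge.

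\begin{lemma}\label{lem:stair}
The arc $xy$ is a free arc of $\beta(a,b)$ if and only if $a$ and $b$ are neighbors on the staircase of $xy$ and $f_a(x)<f_b(x)$.
\end{lemma}
\begin{proof}
Both conditions imply that $xy\in\beta(a,b)$. A site that dominates $a$ or $b$ on $xy$, or lies between them on the staircase, conflicts with $xy$. Conversely, if a site of $R$ conflicts with $xy$, then so does a site of $M(xy)$ that equals or dominates it. If $a$ and $b$ are on the staircase, that site lies strictly between them.
\end{proof}

For a face $\phi$, let $\odd(\phi)$ be the number of unordered pairs of sites that are neighbors on an odd number of the three staircases of $\phi$.

\begin{lemma}\label{lem:local}
For every face $\phi=xyz$,
\[\odd(\phi)\le3\bigl(2|M(\phi)|-|M(xy)|-|M(yz)|-|M(zx)|+1\bigr).\]
\end{lemma}
\begin{proof}
Let $n_j$ be the number of sites that lie on exactly $j$ of the three staircases. A site on any of them belongs to $M(\phi)$. So the expression in parentheses is at least
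\[2(n_1+n_2+n_3)-(n_1+2n_2+3n_3)+1=n_1+1-n_3,\]
and it suffices to show that $\odd(\phi)\le3n_1+3(1-n_3)$.

We claim that if $a\in M(xy)\cap M(zx)$ and $b\in M(xy)\cap M(yz)$ are distinct, then $f_a(x)>f_b(x)$. Suppose not. As $b$ dominates $a$ neither on $xy$ nor on $zx$, we get $f_a(y)>f_b(y)$ and $f_a(z)>f_b(z)$. Then $a$ dominates $b$ on $yz$, a contradiction. The claim also holds after any permutation of $x,y,z$. Applied to two sites in both orders, it shows that $n_3\le1$. Let $o$ be the site that lies on all three staircases, if there is one.

Delete the $n_1$ sites that lie on only one staircase. Let $U_x$ be the set of sites that lie on exactly the two staircases at $x$, and define $U_y,U_z$ likewise. By the claim, the shortened staircase of $xy$ consists of $U_x$, then $o$ if it exists, then $U_y$. The other two have the same form. The sites of $U_x$ are sorted by their values at $x$ in both lists that contain them. Hence every pair of neighbors occurs exactly twice, except for at most one pair in each list when $o$ does not exist. So at most $3(1-n_3)$ pairs occur an odd number of times.

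Now put the deleted sites back one by one. Each insertion destroys at most one pair of neighbors and creates at most two, so it raises this count by at most $3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $e$ be the last arc of an open Voronoi edge on $\beta(a,b)$, and let $\phi=\rgt(e)$. The next arc of the bisector lies on a second edge of $\phi$ and is not free. The third edge of $\phi$ carries no arc of the bisector. By Lemma~\ref{lem:stair}, the sites $a$ and $b$ are neighbors on exactly one staircase of $\phi$. The face $\phi$ and the pair $\{a,b\}$ determine $e$ and the order of $a$ and $b$. Thus there are at most $\sum_\phi\odd(\phi)$ open Voronoi edges. The graph has $2n-4$ faces, each edge lies on two of them, and $\sum_v|M(v)|=n$. Lemmas~\ref{lem:local} and~\ref{lem:euler} therefore give
\[\sum_\phi\odd(\phi)\le3\Bigl(2\sum_\phi|M(\phi)|-2\sum_e|M(e)|+2n-4\Bigr)\le6|R|-12.\]

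Suppose that $\beta(a,b)$ and $\beta(a,c)$ are both closed Voronoi edges, with $b\ne c$. Then $I_{ab}(c)=I_{ac}(b)=\emptyset$, so no arc leaves the cell of $a$ in the nearest-site diagram of $a,b,c$. This is impossible, because $G$ is connected and the cell contains $a$ but not $b$. Hence there are at most $|R|$ closed Voronoi edges.
\end{proof}

\section{Preprocessing for farthest-site queries}\label{sec:query}

We now prove Theorem~\ref{thm:far}. The preprocessing of $G$ is that of Sections~\ref{sec:prelims}--\ref{sec:cotree}, and does not depend on the sites or their weights. Let $S$ be a set of $m$ sites. For $e\in\beta(a,b)$, let $K_{ab}(e)$ be the set of sites of $S$ that conflict with $e$.

We shall use the following procedure, which we call \emph{sweeping} $\beta(a,b)$ with a set $Y\subseteq S$. Compute $I_{ab}(c)$ for all $c\in Y\setminus\{a,b\}$ by Theorem~\ref{thm:tri}. The set $K_{ab}(e)\cap Y$ changes only at the first arcs of the proper intervals and at the successors of their last arcs. Sort these $O(|Y|)$ arcs by order queries, and go around the bisector while maintaining the set. A starting arc is found by a path search on $\pi(a,b)$. The sweep takes $|Y|\,2^{O(\sqrt{\log n})}$ time.

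\subsection{Choosing a net}

A \emph{range} is a set of the form $\{c\in S: f_c(x)>\alpha,\ f_c(y)>\alpha'\}$, where $xy$ is an arc and either threshold may be $-\infty$. Every $K_{ab}(e)$ is a range. The \emph{traces} on a set $Y\subseteq S$ are the intersections of the ranges with $Y$. We use the standard deterministic construction of $\varepsilon$-nets.

\begin{theorem}[\cite{Mat95,CM}]\label{thm:net}
Let $\delta$ be a constant, and consider a family of ranges on $m$ elements. Suppose that every subset $Y$ has $O(|Y|^\delta)$ traces, and that a given subroutine lists them in $O(|Y|^{\delta+1})$ time. For any $s\ge2$, one can compute deterministically in $m\,s^{O(1)}$ time a set of $O(s\log s)$ elements that meets every range of size greater than $m/s$.
\end{theorem}

\begin{lemma}\label{lem:traces}
The traces on $Y$ are exactly the set $Y$, the sets $Y\setminus\{a\}$ for $a\in Y$, and the sets $K_{ab}(e)\cap Y$ for distinct $a,b\in Y$ and $e\in\beta(a,b)$.
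\end{lemma}
\begin{proof}
All these sets are traces. For $Y\setminus\{a\}$, take $x=a$, $\alpha=f_a(a)$ and $\alpha'=-\infty$.

Conversely, let $K$ be the trace defined by $xy$, $\alpha$ and $\alpha'$. Among the sites of $Y\setminus K$ whose value at $y$ exceeds $\alpha'$, let $a$ have the largest value at $x$. Lower $\alpha$ to $f_a(x)$, or to $-\infty$ if there is no such site. Next, among the sites of $Y\setminus K$ whose value at $x$ exceeds the new $\alpha$, let $b$ have the largest value at $y$. Lower $\alpha'$ to $f_b(y)$, or to $-\infty$ if there is no such site. Neither change affects the trace.

If neither $a$ nor $b$ exists, then $K=Y$. If both exist, then $f_a(x)<f_b(x)$. Also $f_b(y)$ is at most the original $\alpha'$, which is less than $f_a(y)$. So $xy\in\beta(a,b)$ and $K=K_{ab}(xy)\cap Y$. If only one exists, say $a$, then $K=\{c\in Y:f_c(x)>f_a(x)\}$. In this case either $K=Y\setminus\{a\}$, or Lemma~\ref{lem:walk} applies with $R=Y\setminus K$ and $v=x$. It gives a site $b'\in R$ and an arc $e\in\beta(a,b')$ with $K=K_{ab'}(e)\cap Y$.
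\end{proof}

By sweeping all bisectors of $Y$ with $Y$, and removing duplicates, we list the $O(|Y|^3)$ traces in $|Y|^4\,2^{O(\sqrt{\log n})}$ time. So Theorem~\ref{thm:net} applies with $\delta=3$, and its running time grows by a factor $2^{O(\sqrt{\log n})}$.

\subsection{Cutting the Voronoi edges}

Set $s=2^{\lceil\sqrt{\log n\log\log n}\rceil}$. The \emph{conflict list} of an interval of $\beta(a,b)$ is the union of the sets $K_{ab}(e)$ over its arcs.

\begin{lemma}\label{lem:cut}
Let $m>s$. In $m\,s^{O(1)}$ time one can compute a set $R\subseteq S$ with $2\le|R|=O(s\log s)$, a partition of its Voronoi edges into $O(s\log s)$ intervals, called \emph{segments}, and the conflict lists of the segments, such that every list has at most $2m/s$ sites.
\end{lemma}
\begin{proof}
Put $k=m/s>1$. Let $R$ be the set given by Theorem~\ref{thm:net}, enlarged to two sites if necessary. If $e\in\beta(a,b)$ is free for $R$, then the range $K_{ab}(e)$ misses $R$, and so $|K_{ab}(e)|\le k$.

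An \emph{entry} is a tuple $(a,b,e,c)$, with $a,b\in R$, such that $e$ and its predecessor $e^-$ on $\beta(a,b)$ are both free for $R$, and $c\in K_{ab}(e)\setminus K_{ab}(e^-)$. We claim that there are $O(ks\log s)$ entries. For the analysis only, form $R'$ by adding to $R$ each other site of $S$ independently with probability $p=1/(2k)$. An entry \emph{survives} if $c$ is the only site of $K_{ab}(e)\cup K_{ab}(e^-)$ in $R'$. This has probability at least $p(1-p)^{2k}\ge p/4$. If the entry survives, then $e^-$ is the last arc of an open Voronoi edge of $R'$ on $\beta(a,b)$, and no other surviving entry gives the same Voronoi edge. The expected size of $R'$ is at most $|R|+s/2$. By Theorem~\ref{thm:linear}, the number of entries is therefore at most $(4/p)\cdot7(|R|+s/2)$, which proves the claim.

Traverse each Voronoi edge of $R$ from its first arc, or from any arc if it is closed. Start a new segment whenever the next arc would make the current conflict list larger than $2k$. Consider a segment that is ended by this rule. Together with the next arc it conflicts with more than $2k$ sites, and at most $k$ of them conflict with its first arc. Each of the others gives an entry at a later arc of the segment or at the next arc. So the segment accounts for more than $k$ entries, and different segments account for different entries. The rule thus ends $O(s\log s)$ segments. There is one further segment for each of the at most $7|R|$ Voronoi edges.

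To compute the Voronoi edges and the segments, sweep each of the $O(|R|^2)$ bisectors of $R$ with $S$. The list of a new segment starts as a copy of the current set $K_{ab}(e)$, and sites are added to it as they enter that set. The total time, including the construction of $R$, is $m\,s^{O(1)}$.
\end{proof}

\subsection{The data structure}

\hd{Preprocessing.}
If $|S|\le s$, we store $S$ as a list. Otherwise we apply Lemma~\ref{lem:cut}. We store $R$, and for each ordered pair $a,b\in R$ the first arcs of the segments on $\beta(a,b)$, in cyclic order. We then build the structure recursively for the conflict list of every segment.

The number of sites falls by a factor of at least $s/2$ in each recursive call, so the depth is $O(\log n/\log s)$. The total number of sites in all subproblems grows by a factor $O(\log s)$ from one level to the next. Over all levels it is at most
\[|S|\cdot(\log s)^{O(\log n/\log s)}=|S|\,2^{O(\sqrt{\log n\log\log n})}.\]
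Each subproblem takes $s^{O(1)}$ time per site, so the construction time has the same form.

\hd{Query.}
Let $v$ be the query vertex. If $S$ is stored as a list, we scan it. Otherwise we find the site $a\in R$ that maximizes $f_a(v)$, and then the site $b$ and the free arc $e\in\beta(a,b)$ of Lemma~\ref{lem:walk}. Binary search with order queries finds the segment on $\beta(a,b)$ that contains $e$. We query the structure of its conflict list, if that list is nonempty, and return the farther of its answer and $a$.

By Lemma~\ref{lem:walk}, every site $c\in S$ with $f_c(v)>f_a(v)$ belongs to this conflict list. The answer is therefore correct, by induction. Each level takes $\tilde O(s)$ time, so a query takes $2^{O(\sqrt{\log n\log\log n})}=n^{o(1)}$ time. This completes the proof of Theorem~\ref{thm:far}.

\end{document}
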